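\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hs}{\mathcal H^1}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\Su}{\mathcal S}
\newcommand{\rS}{\mathrm S}
\newcommand{\rF}{\mathrm F}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ov}{\overline}
\newcommand{\res}{\mathbin{\llcorner}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\noindent{\itshape #1}}

\begin{document}

\title[Spiralling delamination fronts]{Finiteness and logarithmic spiralling of delamination fronts in a two-phase free boundary problem}
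\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of a planar energy for two linearly elastic phases whose common boundary is free to move and to debond. No graph constraint and no bound on the number of components is imposed. For weak adhesion and arbitrary elasticity tensors we prove an $\varepsilon$-regularity theorem: in a ball where the configuration is almost flat, the interface is a single curve made of finitely many coherent and incoherent arcs, each locally of class $C^{1,\beta}$. If one phase is stiffer than the other, the interface winds infinitely many times, at a logarithmic rate, around every point where two such arcs meet. For isotropic phases with different bulk moduli the rate is given, to leading order, by the first Dundurs parameter. These spirals occur in absolute minimizers, so the two-phase analogue of the Mumford--Shah conjecture is false. The main tool is a classification of the energy-minimizing cracks with square-root growth between two elastic half-planes.
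\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two crystalline solids in contact can relieve stress by deforming, by moving their common boundary, or by debonding along it. The bonded portions of the boundary are called \emph{coherent} and the debonded ones \emph{incoherent} \cite{CG,Gu}. This paper is about the points where one kind of interface turns into the other, which we call \emph{delamination fronts}.

Llerena and Piovano \cite{LP} introduced a variational model that contains both kinds of interface, building on the theory of stress driven rearrangement instabilities in \cite{KP}. They proved that minimizers exist in the plane if the number of boundary components is bounded a priori and the outer boundary of one phase is a graph; see also \cite{LP2}. They present this as the first step of a program in which the bound on the components is later removed. Their work leaves open what the energy selects when nothing is prescribed. Do coherent and incoherent portions alternate finitely many times, or can they form a Cantor-like pattern? Is the interface locally a graph, and how do the two portions meet?

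Much is known when only one kind of interface is present. For coherent interfaces between two conductors, partial regularity goes back to \cite{AB,Lin}; see also \cite{FJ}. For incoherent interfaces the model problem is the Mumford--Shah functional, whose multiphase version is studied in \cite{BFG}. The Mumford--Shah conjecture, recently proved in \cite{De} and \cite{OA}, states that a planar minimizing crack is locally a finite union of arcs that are $C^1$ up to their endpoints. The existence of a tangent at a loose end, which excludes spirals, was established in \cite{AM,DFG}. For the Griffith energy of a homogeneous planar body, partial regularity is proved in \cite{BIL,FLS}, and connected minimizing cracks are described in \cite{LLN}. None of these results covers a point at which a crack continues as a coherent interface.

We consider the model of \cite{LP} when the two phases fill the container $\Omega$. A configuration is a pair $(S,u)$, where $S$ is the \emph{substrate}, $\Omega\setminus S$ is the \emph{film}, and $u$ is the displacement. Per unit length, coherent interfaces cost $\varphi_{\rF\rS}$, incoherent interfaces cost $\varphi_\rF+\varphi_\rS$, and cracks inside the phases cost $2\varphi_\rF$ and $2\varphi_\rS$. The relevant parameter is the \emph{adhesion}
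\[
g:=\frac{\varphi_\rF+\varphi_\rS-\varphi_{\rF\rS}}{\varphi_{\rF\rS}}>0 .
\]
For small $g$ we answer the questions above in every ball where the configuration is almost flat.
\begin{itemize}
\item[-] For any two elasticity tensors there are no cracks or inclusions inside the phases, and the interface carries finitely many fronts (Theorem \ref{thm:structure}).
\item[-] If one phase is stiffer than the other, then every front is the centre of a double spiral, whose polar angle at distance $r$ is comparable to $g\log(1/r)$. For isotropic phases with different bulk moduli the angle is
\[
\frac{\alpha+o(1)}{\pi}\;g\,\log\frac1r ,
\]
where $\alpha$ is the first Dundurs parameter \cite{Du} and $o(1)$ vanishes as $r\to0$ and then $g\to0$ (Theorem \ref{thm:spiral}).
\item[-] Fronts, and hence spirals, occur in the absolute minimizers of a Dirichlet problem (Theorem \ref{thm:existence}).
\end{itemize}
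Thus a minimizing interface need not be a finite union of $C^1$ arcs, or a graph in any direction, even though the surface tensions are isotropic and all material coefficients are constant. For the same pairs of materials and every $g>0$, we also show that a $C^1$ interface has no fronts (Theorem \ref{thm:C1}). Spiralling interfaces are known for asymmetric segregation systems \cite{TVZ} and in connection with the Alt--Caffarelli--Friedman formula \cite{AK}. Here they are forced by energy minimization.

The mechanism is as follows. Near a front the displacement resembles Williams' interface crack field \cite{Ri,Su,Wi}, whose opening is $x^{1/2+i\varepsilon}$, and Griffith's criterion fixes its amplitude. This field exerts on the interface a normal configurational force \cite{Es} of size $g/r$. Only curvature can balance that force, so the tangent turns by an angle of order $g$ at every scale.

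The main difficulty is to show that Williams' field is the only possible profile. As $g\to0$, the blow-ups minimize a delamination energy between two half-planes. This is a thin one-phase problem \cite{CRS} for a complex-valued function, whose positive and negative frequencies carry different weights. For equal weights it is the vectorial problem of \cite{DT}. For different weights the profile oscillates and is not homogeneous, so the usual route through homogeneous blow-ups is unavailable. We instead multiply the complex potential by $(1-t/z)^{1/2+i\varepsilon}$. This moves one tip by $t$ and leaves the rest of the crack in place, and the energy turns out to be \emph{exactly affine} in $t$. All these competitors are therefore minimizers, which forces the crack to be a half-line (Theorem \ref{thm:flat}). Two competitors whose energy increments add up to zero are also the source of rigidity in \cite{De}, where they are translations of a compact piece of the crack. To reach the limit problem we use decay estimates by compactness in the manner of \cite{CFI,DCL}, together with the Korn inequality of \cite{CCS}.

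We do not treat a vapor phase, anisotropic surface tensions, or the non-interpenetration constraint. For large $g$ we prove only Theorem \ref{thm:C1}.

Section \ref{sec:notation} fixes the notation and lists the results we quote. Section \ref{sec:setting} contains the model and the main statements. We prove Theorem \ref{thm:flat} in Section \ref{sec:flat}, and we show in Section \ref{sec:interface} that the interface is a curve. Theorems \ref{thm:structure}, \ref{thm:spiral} and \ref{thm:C1} are proved in Section \ref{sec:fronts}, and Theorem \ref{thm:existence} in Section \ref{sec:existence}.

\section{Notation}\label{sec:notation}

\subsection*{Sets and functions}
We identify $\R^2$ with $\C$ and $\R\times\{0\}$ with $\R$. We write $\R^2_\pm:=\{\pm x_2>0\}$, $B_r(x)$ for open balls, $B_r:=B_r(0)$, and $B_r^\pm(x):=B_r(x)\cap\R^2_\pm$. Lebesgue measure, in one or two dimensions, is denoted by $|\cdot|$. The complex derivatives are $\partial$ and $\bar\partial$. The traces of a function $v$ on $\R$ from above and below are $v^\pm$, and $[v]:=v^+-v^-$.

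\subsection*{Geometric measure theory}
The reduced boundary of $S$ is $\partial^*S$, and $S^{(0)}$, $S^{(1)}$ are its points of density $0$ and $1$. We use two facts about curves.
\begin{itemize}
\item[(F)] A compactly supported integral $1$-current with boundary $\delta_Q-\delta_P$, $P\ne Q$, is the sum of a simple rectifiable arc from $P$ to $Q$ and countably many closed curves, and the masses add \cite[4.2.25]{Fe}.
\item[(T)] A $2$-bi-Lipschitz embedding $\R\to\R^2$ extends to a homeomorphism of $\R^2$ that is bi-Lipschitz with a universal constant \cite{Tu}.
\end{itemize}

\subsection*{Linear elasticity}
We denote by $GSBD^2(O)$ the generalized special functions of bounded deformation \cite{DM} whose strain $e(u)$ is in $L^2$ and whose jump set $J_u$ has finite length. In the first two statements, $O$ is a bounded connected Lipschitz domain.
\begin{itemize}
\item[(K)] For $u\in GSBD^2(O)$ there are $v\in H^1(O;\R^2)$ and $Z\subset O$ such that $u=v$ on $O\setminus Z$, $\Hs(\partial^*Z)+|Z|^{1/2}\le C_O\Hs(J_u)$, and $\|e(v)\|_{L^2}\le C_O\|e(u)\|_{L^2}$ \cite{CCS}.
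\item[(C)] Let $\|e(u_k)\|_{L^2(O)}+\Hs(J_{u_k})$ be bounded. Along a subsequence, $A:=\{|u_k|\to\infty\}$ has finite perimeter, and there is $u\in GSBD^2(O)$, vanishing on $A$, such that $u_k\to u$ a.e.\ in $O\setminus A$, $e(u_k)\rightharpoonup e(u)$ in $L^2(O\setminus A)$, and $\Hs(J_u)\le\liminf_k\Hs(J_{u_k})$ \cite{CC}.
\item[(J)] On a bounded John domain, $\|\nabla u-R\|_{L^2}\le C\|e(u)\|_{L^2}$ for some skew matrix $R$, where $C$ depends only on the John constant \cite{ADM}. In particular this holds uniformly on bi-Lipschitz images of half-discs. By exhaustion it holds there for every $u\in H^1_\loc$.
\item[(R)] Let $v$ solve a constant-coefficient elasticity system in each of $B_r^\pm$. Suppose that on $\R$ either the tractions vanish or the displacement and the traction are continuous. Then $v$ is smooth up to $\R$ from each side, and $\sup_{B_{r/2}}|\nabla v|^2\le Cr^{-2}\int_{B_r\setminus\R}|\nabla v|^2$. This is classical and follows by tangential differentiation.
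\end{itemize}

\section{Mathematical setting and main results}\label{sec:setting}

\subsection{The two-phase model}
Let $\Omega\subset\R^2$ be open and bounded. We normalize $\varphi_{\rF\rS}=1$ and assume the following throughout.
\begin{itemize}
\item[(H1)] $W_j(M)=\frac12\mathsf C_jM:M$ for $j=\rS,\rF$, where $\mathsf C_j$ is a constant, symmetric, positive definite operator on symmetric matrices.
\item[(H2)] $\varphi_\rS,\varphi_\rF\in[1/N,N]$ are constants, where $N\ge2$, and $g:=\varphi_\rS+\varphi_\rF-1>0$.
\end{itemize}
Unless stated otherwise, constants depend only on $\mathsf C_\rS$, $\mathsf C_\rF$ and $N$. Orthogonal changes of coordinates move the tensors within a compact family. In compactness arguments we always pass to a subsequence along which the tensors converge.

A \emph{configuration} is a pair $(S,u)$, where $S\subset\Omega$ has finite perimeter and $u\in GSBD^2(\Omega)$. Its energy in a Borel set $B\subset\Omega$ is $\F(S,u;B):=\W(B)+\Su(B)$, where
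\begin{align*}
\W(B)&:=\int_{B\cap S}W_\rS(e(u))\,dx+\int_{B\setminus S}W_\rF(e(u))\,dx,\\
\Su(B)&:=\Hs(B\cap\partial^*S\setminus J_u)+(1+g)\Hs(B\cap\partial^*S\cap J_u)\\
&\qquad+2\varphi_\rS\Hs(B\cap J_u\cap S^{(1)})+2\varphi_\rF\Hs(B\cap J_u\cap S^{(0)}).
\end{align*}
We abbreviate $\F(B):=\F(S,u;B)$ and set $\Sigma:=\partial^*S\cup J_u$. The stress $\sigma(u)$ is $\mathsf C_je(u)$ in phase $j$.

\begin{definition}
Let $\Lambda\ge0$. A configuration is a \emph{$\Lambda$-minimizer} if
\[
\F(S,u;B_r(x))\le\F(S',u';B_r(x))+\Lambda r^{3/2}
\]
whenever $B_r(x)\Subset\Omega$ and $(S',u')$ agrees with $(S,u)$ outside a compact subset of $B_r(x)$. The \emph{coherent} and \emph{incoherent} interfaces are $\partial^*S\setminus J_u$ and $\partial^*S\cap J_u$. A point is a \emph{front} if each of its neighbourhoods meets both of them in sets of positive length.
\end{definition}

The rescaling $(S,u)\mapsto\big((S-x)/r,\ r^{-1/2}u(x+r\,\cdot)\big)$ replaces $\Lambda$ by $\Lambda\sqrt r$.

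\begin{remark}
The surface energy is that of \cite{LP} for a filled container and isotropic tensions, written in weak form and without geometric constraints. The error term accounts for a bounded mismatch strain and for a volume penalization $\lambda\big||S|-\mathrm v\big|$. Indeed, a local minimizer of the energy with these terms satisfies $\F(B_r(x))\le Cr$, by comparison with one phase and $u=0$ in the ball. For configurations that obey this bound, the additional terms vary by at most $Cr^{3/2}$.
\end{remark}

\subsection{Main results}
We say that $(S,u)$ is \emph{$\delta$-flat} in $B_R(x)\Subset\Omega$ if there is a half-plane $\Pi$ with $x\in\partial\Pi$ such that
\[
|(S\triangle\Pi)\cap B_R(x)|\le\delta R^2,\qquad \F(B_R(x))\le(2+\delta)R,\qquad\Lambda\sqrt R\le\delta .
\]

\begin{theorem}[Structure of the interface]\label{thm:structure}
There are $\delta_0,g_0,\beta>0$ with the following property. Let $g\le g_0$, and let $(S,u)$ be a $\Lambda$-minimizer that is $\delta_0$-flat in $B_R(x)$. Then there is an arc $\Gamma$, with a $2$-bi-Lipschitz arclength parametrization $\gamma$, such that:
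\begin{itemize}
\item[(i)] in $B_{R/2}(x)$ we have $\partial^*S=\Gamma$ and $J_u\subset\Gamma$ up to $\Hs$-null sets, and $u\in H^1(B_{R/2}(x)\setminus\Gamma;\R^2)$;
\item[(ii)] $\Gamma$ contains finitely many fronts;
\item[(iii)] each of the open arcs into which the fronts divide $\Gamma$ is locally $C^{1,\beta}$ and, up to a null set, is entirely coherent or entirely incoherent.
\end{itemize}
\end{theorem}

To describe the fronts we consider two classes of materials.
\begin{itemize}
\item[(O)] The phases are \emph{ordered}: $\mathsf C_\rS-\mathsf C_\rF$ is positive definite. The opposite order is covered by exchanging the names of the phases.
\item[(I)] The phases are \emph{isotropic}, $\mathsf C_jM=\lambda_j(\operatorname{tr}M)I+2\mu_jM$, and $\lambda_\rS+\mu_\rS\ne\lambda_\rF+\mu_\rF$. In this case we set
\[
Y_j:=\frac{4\mu_j(\lambda_j+\mu_j)}{\lambda_j+2\mu_j},\qquad\alpha:=\frac{Y_\rS-Y_\rF}{Y_\rS+Y_\rF}.
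\]
\end{itemize}
Let $x_0$ be one of the fronts in Theorem \ref{thm:structure}. After reparametrizing, and reflecting the plane if necessary, we may assume that $x_0=\gamma(0)$, that the incoherent arc corresponds to $t>0$, and that $S$ lies to the right of $\gamma$. Let $\vartheta(t)$ be a determination of $\arg(\gamma(t)-x_0)$ that is continuous for $t\neq0$.

\begin{theorem}[Fronts are spirals]\label{thm:spiral}
In the setting of Theorem \ref{thm:structure}, the following holds at every front.
\begin{itemize}
\item[(i)] Assume {\rm(O)}. There are $c,C,g_1>0$ such that, if $g\le g_1$, then
\[
cg\le\liminf_{t\to0}\frac{\vartheta(t)}{\log(1/|t|)}\le\limsup_{t\to0}\frac{\vartheta(t)}{\log(1/|t|)}\le Cg .
\]
\item[(ii)] Assume {\rm(I)}. For every $\eta>0$ there is $g_\eta>0$ such that, if $g\le g_\eta$, then
\[
\limsup_{t\to0}\left|\frac{\vartheta(t)}{\log(1/|t|)}-\frac{\alpha g}{\pi}\right|\le\eta g .
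\]
\end{itemize}
\end{theorem}

\begin{theorem}[Existence of minimizers with fronts]\label{thm:existence}
Let $\Omega=B_2$ and $\varphi_\rS=\varphi_\rF=(1+g)/2$. There are $u_0\in H^1(B_2\setminus\R;\R^2)$ and $g_2>0$ such that, for $g\le g_2$, the problem
\[
\min\big\{\F(S,u;B_2):\ S=\R^2_-\text{ and }u=\sqrt g\,u_0\text{ in }B_2\setminus\ov{B_1}\big\}
\]
has a solution, and every solution has a front in $B_1$ to which Theorem \ref{thm:structure} applies. Under {\rm(O)}, or under {\rm(I)} with $\alpha\ne0$, every solution therefore contains an infinite spiral when $g$ is small.
\end{theorem}

\begin{theorem}[Arbitrary adhesion]\label{thm:C1}
Assume {\rm(O)}, or {\rm(I)} with $\alpha\ne0$, and let $g>0$ be arbitrary. Let $(S,u)$ be a $\Lambda$-minimizer. Suppose that, near a point $x_0\in\partial S$, the set $S$ is the subgraph of a $C^1$ function and $J_u\subset\partial S$. Then $x_0$ is not a front.
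\end{theorem}

These results rest on the analysis of a fixed straight interface. Let $W_0:=W_\rF$ on $\R^2_+$ and $W_0:=W_\rS$ on $\R^2_-$, and define
\[
\mathcal G(v;B):=\int_{B\setminus\R}W_0(e(v))\,dx+\big|\{x\in B\cap\R:[v](x)\ne0\}\big| .
\]
We call $v$ a \emph{flat minimizer} if it minimizes $\mathcal G$ under perturbations in $H^1(\R^2\setminus\R;\R^2)$ with bounded support and if, for some $M_0$,
\begin{equation}\label{eq:growth}
\int_{B_r(x)\setminus\R}|\nabla v|^2\le M_0r\qquad\text{for all }x\in\R,\ r>0 .
\end{equation}
By Poincar\'e's inequality, $[v]$ is then $\frac12$-H\"older continuous on $\R$.

\begin{theorem}[Classification of flat minimizers]\label{thm:flat}
For any tensors satisfying {\rm(H1)} and any flat minimizer $v$, the set $K:=\{[v]\ne0\}$ is empty, or all of $\R$, or a half-line. If $K=(0,\infty)$, then
\begin{equation}\label{eq:williams}
L[v](x)=c_0\,x^{\omega}\quad\text{for }x>0,\qquad|\omega c_0|^2=\frac1\pi\Big(\frac1a+\frac1b\Big).
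\end{equation}
Here $a$, $b$ and $L$ are given by Lemma \ref{lem:normal}, $c_0\in\C$, and $\omega:=\frac12+i\varepsilon$ with $e^{2\pi\varepsilon}=b/a$.
\end{theorem}

\section{Delamination along a straight interface}\label{sec:flat}

In this section constants may also depend on $M_0$. For $a,b>0$ and complex-valued functions on $\R^2_+$ we write
\[
q(U,V):=a\,\partial U\,\ov{\partial V}+b\,\bar\partial U\,\ov{\bar\partial V},\qquad
q(U):=q(U,U)=\frac{a+b}4|\nabla U|^2+\frac{a-b}2\det\nabla U .
\]
Integrals of $q$ are taken over $\R^2_+$.

\begin{lemma}\label{lem:normal}
There are $a,b>0$ and an invertible real-linear map $L:\R^2\to\C$, depending only on the tensors, with the following property. Let $v$ be a flat minimizer, and let $U$ be the Poisson extension of $w:=L[v]$ to $\R^2_+$. Then $U$ is $\frac12$-H\"older continuous, $\int_{B_r^+(x)}|\nabla U|^2\le Cr$ for $x\in\R$ and $r>0$, and $U$ minimizes
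\[
\int q(U)+|\{x\in\R:U(x)\neq0\}|
\]
under $H^1$ perturbations with bounded support. If $v'$ and $V$ are $H^1$ functions with bounded support, on $\R^2\setminus\R$ and $\R^2_+$ respectively, and $V=L[v']$ on $\R$, then
\begin{equation}\label{eq:traction}
\int\sigma(v):e(v')=2\Re\int q(U,V).
\end{equation}
\end{lemma}

\begin{proof}
For $\phi\in H^{1/2}(\R;\R^2)$ let $\mathcal E(\phi)$ be the minimum of $\int W_0(e(v'))$ among fields with $\nabla v'\in L^2(\R^2\setminus\R)$ and $[v']=\phi$. By Korn's inequality and the trace theorem, the quadratic form $\mathcal E$ is comparable to the square of the $H^{1/2}$ seminorm. It is invariant under translations and dilations. Hence it has a Fourier symbol $|\xi|A+i\xi B$, where $A$ is real, symmetric and positive definite, and $B$ is real and skew.

Take $L:=A^{1/2}$. Real skew $2\times2$ matrices are multiples of the multiplication by $i$. Therefore $\mathcal E(\phi)$ is a combination, with positive coefficients, of the squared $H^{1/2}$ seminorms of the positive and negative frequency parts of $L\phi$. In other words, for suitable $a,b>0$, it equals $\int q(V)$, where $V$ is the harmonic extension of $L\phi$. Since $\det\nabla V$ is a null Lagrangian, every other extension has larger energy.

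The H\"older bound for $U$ follows from the one for $w$. For the energy bound, split $w-w(x)$ with a cutoff at scale $2r$. Use \eqref{eq:growth} and the trace theorem for the inner part, and the Poisson formula for the outer part.

Let $\chi_R$ be a standard radial cutoff between $B_R$ and $B_{2R}$. Let $v_R$ attain $\mathcal E(\chi_R[v])$, and let $U_R$ be the Poisson extension of $\chi_Rw$. For large $R$ we have $\int|\nabla v_R|^2\le CR$. In $B_R$ the field $v-v_R$ has continuous displacement and traction. By (R) and the Poisson formula,
\begin{equation}\label{eq:approx}
|\nabla(v-v_R)|+|\nabla(U-U_R)|\le CR^{-1/2}\qquad\text{in }B_{R/2}.
\end{equation}
Identity \eqref{eq:traction} holds for $v_R$ and $U_R$, because both sides are twice the bilinear form of $\mathcal E$. Letting $R\to\infty$ proves it for $v$ and $U$.

Finally, fix $V$. The infimum of $\int W_0(e(v'))$ over fields with bounded support and $L[v']=V$ on $\R$ equals $\mathcal E(L^{-1}V)$, which is at most $\int q(V)$. Together with \eqref{eq:traction}, this transfers minimality from $v$ to $U$.
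\end{proof}

For $H$ holomorphic in $\C\setminus\R$, with locally finite Dirichlet energy up to $\R$, we set
\[
U_H(z):=H(z)-H(\bar z),\qquad w_H:=H^+-H^-,\qquad p_H:=aH^++bH^- .
\]
We have $d\ov V\wedge d\big(aH(z)+bH(\bar z)\big)=2i\,q(U_H,V)\,dx_1\wedge dx_2$. Hence Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int_\R\ov V\,dp_H=2i\int q(U_H,V)
\end{equation}
for $V\in H^1(\R^2_+)$ with bounded support. The left side is the duality between $H^{1/2}$ and $H^{-1/2}$. Finiteness of the energy is needed only near the support of $V$.

Every harmonic function on $\R^2_+$ has the form $U_H$, and $H$ is unique up to an additive constant. For the function $U$ of Lemma \ref{lem:normal} we write $U=U_H$ and $p:=p_H$. Since $|H'(z)|\le C|\Im z|^{-1/2}$, the function $H$ is $\frac12$-H\"older continuous on each closed half-plane. Minimality, applied to complex multiples of $V$, gives
\begin{equation}\label{eq:EL}
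\int q(U,V)=0=\int_\R\ov V\,dp\qquad\text{whenever }V=0\text{ on }\R\setminus K .
\end{equation}
In particular $p$ is locally constant on $K$, and $\int\zeta\ov w\,dp=0$ for every $\zeta\in C_c^\infty(\R)$.

\begin{lemma}\label{lem:nondeg}
There is $c>0$ such that, if $|w|\le c\sqrt r$ on $(x-r,x+r)$, then $w(x)=0$.
\end{lemma}

\begin{proof}
By scaling, let $x=0$ and $r=1$. Let $I'\Subset I\subset(-1,1)$ be intervals, and set $d:=\operatorname{dist}(I',\partial I)$. Write $U=U_1+U_2$, where $U_1$ is the Poisson extension of $w\mathbf 1_I$. Take a real $\zeta\in C_c^\infty(I\times(-1,1))$ with $\zeta=1$ on $I'$ and $|\nabla\zeta|\le C/d$, whose support has distance at least $d/2$ from $\partial I$. On $\R\cap\operatorname{supp}\zeta$ we have $|\nabla U_2|\le C/d$. We compare $U$ with $U-\zeta U_1$ and use \eqref{eq:EL} twice:
\[
|K\cap I'|\le\int q(\zeta U_1)=-\Re\int q(U_2,\zeta^2U_1)+\frac{a+b}4\int|U_1|^2|\nabla\zeta|^2\le\frac C{d^2}\int_I(|w|+|w|^2).
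\]
The last step uses \eqref{eq:stokes} for $U_2$, and the fact that the Poisson kernel is a contraction on $L^2$.

Let $I_j:=\{|x|<\frac14+2^{-j-2}\}$ and $m_j:=|K\cap I_j|$. The inequality gives $m_0\le Cc$. If $m_j<|I_j|$, every point of $I_j$ is within distance $m_j$ of a zero of $w$, so $|w|\le C\sqrt{m_j}$ on $I_j$. Hence $m_{j+1}\le C4^jm_j^{3/2}$. For small $c$ this implies $m_j\to0$. Since $K$ is open, it does not meet $(-\frac14,\frac14)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose that $K\neq\emptyset$ and $K\ne\R$. After a translation, and a reflection of the elastic problem if necessary, $w(0)=0$ and $(0,\ell)\subset K$ for some $\ell>0$. We normalize $H^\pm(0)=0$. Then $|H(z)|\le C|z|^{1/2}$, and $p=0$ on $(0,\ell)$. The powers $z^\omega$ and $(z-t)^\omega$ are taken with argument in $(0,2\pi)$. Note that
\[
e^{2\pi i\omega}=-a/b,\qquad\omega+\ov\omega=1 .
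\]

\step{Step 1 (The tip is isolated).}
The function $G:=z^{-\omega}H$ is bounded, and its Dirichlet energy on dyadic annuli is uniformly bounded. On $(0,\ell)$ we have $w_G=x^{-\omega}p/a=0$. On the negative axis, $w_G=x^{-\omega}w$ and $p_G=x^{-\omega}p$.

For small $r$, let $\chi$ be a standard radial cutoff that equals $1$ on $\{2r\le|z|\le\ell/2\}$ and is supported in $\{r<|z|<\ell\}$. Define
\[
E_r:=\int\chi\,q(U_G),\qquad J_r:=\int_\R\chi\,\ov{w_G}\,p_G\,\frac{dx}x .
\]
Below, $O(1)$ is uniform in $r$. Apply \eqref{eq:stokes} to $G$ with $V=\chi U_G$. Only the negative axis contributes to the left side. There $dp_G=x^{-\omega}dp-\omega p_G\,dx/x$, and the first term drops out by \eqref{eq:EL}. Thus
\begin{equation}\label{eq:EJ}
-\omega J_r=2iE_r+O(1).
\end{equation}
On the other hand, $\Im(\ov{w_G}p_G)=-(a+b)\Im(G^+\ov{G^-})$. The product $G^+\ov{G^-}$ is the trace of the bounded holomorphic function $G(z)\ov{G(\bar z)}$. By Stokes' theorem,
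\[
\int_\R\chi\,G^+\ov{G^-}\,\frac{dx}x=\int_{\R^2_+}G(z)\ov{G(\bar z)}\;d\chi\wedge\frac{dz}z=O(1).
\]
So $\Im J_r=O(1)$. Since \eqref{eq:EJ} gives $\Im J_r=-E_r/|\omega|^2+O(1)$, we conclude that $E_r$ is bounded.

Hence $U_G$ has finite energy near the origin. On $\{\frac12<|z|<2\}\cap\R^2_+$ the functions $U_G(\rho\,\cdot)$ are uniformly H\"older continuous and vanish on the positive axis. Their energy tends to zero as $\rho\to0$, so they tend to zero uniformly. This means that $w(x)=o(|x|^{1/2})$ as $x\uparrow0$. We apply Lemma \ref{lem:nondeg} with $r=|x|/2$ and find, after decreasing $\ell$, that $w=0$ on $(-\ell,0)$. Now $G$ is bounded and continuous across $(-\ell,\ell)\setminus\{0\}$. It is therefore holomorphic in $B_\ell$.

\step{Step 2 (Sliding the tip).}
For $|t|<\ell/4$ let $\eta_t(z):=(1-t/z)^\omega$, with the principal branch, and let $H_t:=\eta_tH$. Denote the associated functions by $U_t,w_t,p_t$. In $B_\ell$ we have $H_t=(z-t)^\omega G$. Hence $U_t$ has locally finite energy, $w_t=0$ on $(-\ell,t)$, and $p_t=0$ on $(t,\ell)$. At real points outside the segment between $0$ and $t$,
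\begin{equation}\label{eq:key}
w_t=\eta_tw,\qquad p_t=\eta_tp,\qquad\ov{\eta_t}\,\eta_t'=\frac{\omega t}{x^2}\Big(1-\frac tx\Big)^{\omega+\ov\omega-1}=\frac{\omega t}{x^2}.
\end{equation}
Let $N_R(t):=\int q(U_t,\chi_RU_t)$. On $(-\ell,\ell)$ both $\ov{w_t}\,dp_t$ and $\ov wp$ vanish. Therefore \eqref{eq:stokes}, \eqref{eq:EL} and \eqref{eq:key} give
\[
2iN_R(t)=\omega t\int_{\{|x|\ge\ell\}}\chi_R\,\frac{\ov w\,p}{x^2}\,dx .
\]
In particular,
\begin{equation}\label{eq:affine}
N_R(t)+N_R(-t)-2N_R(0)=0 .
\end{equation}

Set $V_t:=U_t-U$. Let $\Delta_R(t)\ge0$ be the increase in total energy from $U$ to the competitor $U+\chi_RV_t$. The length term increases by at most $-t$, so
\begin{equation}\label{eq:sum}
\Delta_R(t)+\Delta_R(-t)\le\int\Big(q(\chi_RV_t)+q(\chi_RV_{-t})+2\Re q\big(U,\chi_R(V_t+V_{-t})\big)\Big).
\end{equation}
The left side of \eqref{eq:affine} is the integral of
\[
q(V_t,\chi_RV_t)+q(V_{-t},\chi_RV_{-t})+q\big(U,\chi_R(V_t+V_{-t})\big)+q(V_t+V_{-t},\chi_RU).
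\]
In $B_R^+$ this coincides with the integrand in \eqref{eq:sum}. On $B_{2R}^+\setminus B_R$, use the norm $\|\cdot\|_{L^\infty}+\|\nabla\cdot\|_{L^2}$. Since $\eta_t=1-\omega t/z+O(|z|^{-2})$, the norms of $U$, $V_{\pm t}$ and $V_t+V_{-t}$ are $O(R^{1/2})$, $O(R^{-1/2})$ and $O(R^{-3/2})$. So the annulus contributes $O(1/R)$ to both integrals. It follows that $\Delta_R(t)+\Delta_R(-t)\le C/R$, and hence $\Delta_R(t)\to0$.

\step{Step 3 (Rigidity).}
Fix $t\in(0,\ell/4)$. Let $V$ be smooth with bounded support, and let its trace be supported in $K\setminus[0,t]$. We compare $U$ with $U+\chi_RV_t+\tau V$ and let $R\to\infty$. This gives
\[
0\le2\Re\int q(U_t,\tau V)+|\tau|^2\int q(V)\qquad\text{for all }\tau\in\C .
\]
Thus $\int q(U_t,V)=0$, and $p_t=\eta_tp$ is locally constant on $K\setminus[0,t]$. But $p$ is also locally constant there, and $\eta_t'\neq0$. We conclude that $p=0$ on all of $K$.

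The function $H(z)\ov{H(\bar z)}$ is holomorphic in $\R^2_+$ and continuous up to $\R$. Its trace is $|H^+|^2\ge0$ on $\R\setminus K$. On $K$, where $H^-=-\frac abH^+$ and $w\ne0$, its trace is $-\frac ab|H^+|^2<0$. By reflection it extends to an entire function bounded by $C|z|$, so it is a multiple of $z$. It is negative exactly on $K$, and therefore $K=(0,\infty)$. Now $G$ is entire and bounded, hence constant. This gives $w=c_0x^\omega$ for $x>0$.

\step{Step 4 (The amplitude).}
On the positive axis $H^+=\frac b{a+b}w$ and $H^-=-\frac a{a+b}w$. So the holomorphic function $z\,\partial U\,\ov{\bar\partial U}$ is the constant $ab|\omega c_0|^2/(a+b)^2$. Transport $U$ by the diffeomorphisms $z\mapsto z+\tau\chi_1(z)$, with $\tau$ real and small. The integral of $\det\nabla U$ does not change, and the length decreases by $\tau$. Stationarity gives
\[
1=\frac{a+b}4\int\big(|\nabla U|^2\partial_1\chi_1-2\,\partial_1U\cdot\nabla U\nabla\chi_1\big)
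=\pi(a+b)\,z\,\partial U\,\ov{\bar\partial U}.
\]
For the second equality we used polar coordinates and the identity $r(2\partial_1U\cdot\partial_rU-|\nabla U|^2\cos\theta)=4\Re(z\,\partial U\,\ov{\bar\partial U})$. This proves \eqref{eq:williams}.
\end{proof}

Let $v$ be a flat minimizer with $K=(0,\infty)$. By (R) it is smooth up to $\R\setminus\{0\}$ from each side. We define the \emph{driving force} on the interface by
\begin{equation}\label{eq:force}
f:=\big[\,W_0(e(v))-\sigma(v)e_2\cdot\partial_2v\,\big]\qquad\text{on }\R\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem:force}
Under {\rm(O)}, $xf(x)>0$ for all $x<0$. Under {\rm(I)}, $\varepsilon\ne0$, and for $x>0$ the function $xf(x)$ is periodic in $\log x$, with period $\pi/|\varepsilon|$ and mean $\alpha/\pi$.
\end{lemma}

\begin{proof}
Assume (O). On the negative axis $[\nabla v]=[\partial_2v]\otimes e_2$ and the traction is continuous. With $e^\pm:=e(v)^\pm$,
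\[
f=W_\rF(e^+)-W_\rS(e^-)-\mathsf C_\rF e^+:(e^+-e^-)=W_\rF(e^-)-W_\rS(e^-)-W_\rF(e^+-e^-).
\]
This is negative unless $e^-=0$. By \eqref{eq:traction} and \eqref{eq:stokes}, the traction is the image of $p'$ under an invertible real-linear map. For $x<0$, the function $p=(a+b)H$ is a nonzero multiple of $|x|^\omega$. So the traction does not vanish, and $e^-\neq0$.

Assume (I), and put $\kappa_j:=(\lambda_j+3\mu_j)/(\lambda_j+\mu_j)$. We use the Kolosov--Muskhelishvili representation \cite{Mu}. An equilibrium field with continuous traction is described by a function $\Phi$, holomorphic in $\C\setminus\R$, such that $\sigma_{11}+\sigma_{22}=4\Re\Phi$ and, on $\R$,
\[
\sigma_{22}-i\sigma_{12}=\Phi^++\Phi^-,\qquad2\mu_\rF\partial_1v^+=\kappa_\rF\Phi^+-\Phi^-,\qquad2\mu_\rS\partial_1v^-=\kappa_\rS\Phi^--\Phi^+ .
\]
Define $a,b$ by
\[
\frac2a=\frac{\kappa_\rF}{\mu_\rF}+\frac1{\mu_\rS},\qquad\frac2b=\frac{\kappa_\rS}{\mu_\rS}+\frac1{\mu_\rF},
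\]
and let $H':=\Phi/a$ in $\R^2_+$ and $H':=\Phi/b$ in $\R^2_-$. Then $[v]'=w_H'$ and $\sigma e_2=ip_H'$. For the fields that attain $\mathcal E$, the energy is $-\frac12\int\sigma e_2\cdot[v]$, which equals $\int q(U_H)$ by \eqref{eq:stokes}. So Lemma \ref{lem:normal} holds with these $a,b$ and with $L$ the identity. By \eqref{eq:approx} the formulas remain valid for flat minimizers. We compute
\[
\frac1a-\frac1b=\frac1{\lambda_\rF+\mu_\rF}-\frac1{\lambda_\rS+\mu_\rS}\neq0,\qquad\frac1a+\frac1b=4\Big(\frac1{Y_\rF}+\frac1{Y_\rS}\Big).
\]
In particular $\varepsilon\neq0$. For $x>0$ the traction vanishes, $\sigma_{11}^\pm=\pm4\Re\Phi^+$, and $W_j=\sigma_{11}^2/(2Y_j)$. Hence
\[
f=8(\Re\Phi^+)^2\Big(\frac1{Y_\rF}-\frac1{Y_\rS}\Big),\qquad\Phi^+=\frac{ab}{a+b}\,\omega c_0\,x^{-1/2+i\varepsilon}.
\]
By \eqref{eq:williams}, the mean of $x(\Re\Phi^+)^2$ over a period is $\big(8\pi(1/Y_\rF+1/Y_\rS)\big)^{-1}$. The mean of $xf$ is therefore $\alpha/\pi$.
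\end{proof}

\section{Regularity of the interface}\label{sec:interface}

In this section $(S,u)$ is a $\Lambda$-minimizer. We first exclude small cracks and inclusions.

\begin{lemma}\label{lem:elimination}
There is $\delta_1>0$ such that, if $B_r(x)\subset\Omega$ and $\F(B_r(x))+\Lambda r^{3/2}\le\delta_1r$, then $\Hs(\Sigma\cap B_{r/2}(x))=0$. In that case $B_{r/2}(x)$ lies in one phase and $u\in H^1(B_{r/2}(x);\R^2)$.
\end{lemma}

\begin{proof}
Put $m(r):=\F(B_r(x))/r$. We claim that, for suitable $\theta\in(0,\frac14)$ and $C$,
\[
m(\theta r)\le\tfrac12m(r)+C\Lambda\sqrt r\qquad\text{whenever $m(r)$ is small enough.}
\]
Iterating the claim at every point of $B_{r/2}(x)$ shows that $\Sigma$ has zero density there, so it is $\Hs$-null there. The last assertion then follows from (K).

Suppose that the claim fails for a given $\theta$. After rescaling we obtain $\Lambda_k$-minimizers in $B_1$ with $\delta_k:=\F_k(B_1)\to0$ and $m_k(\theta)>\delta_k/2+k\Lambda_k$. In particular $\Lambda_k=o(\delta_k)$. Along a subsequence one phase fills most of $B_1$; let $W$ be its energy density. Let $Z_k$ be the union of the other phase and the exceptional set in (K). Its area and its perimeter in $B_1$ tend to zero. Outside $Z_k$ we have $u_k=a_k+\sqrt{\delta_k}\,v_k$, where $a_k$ is an infinitesimal rigid motion and $v_k\rightharpoonup v$ in $H^1(B_1)$.

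By slicing, there are radii $\rho_k\to\rho\in[\frac12,\frac34]$ such that $\partial B_{\rho_k}$ meets $Z_k\cup\Sigma_k$ in a null set and $v_k$ is bounded in $H^1(\partial B_{\rho_k})$. After a dilation these traces converge strongly in $H^{1/2}$. So every $V\in v+H^1_0(B_\rho)$ is, up to the same dilation, a strong $H^1$ limit of fields $V_k$ equal to $v_k$ on $\partial B_{\rho_k}$. We fill $B_{\rho_k}$ with the main phase and the displacement $a_k+\sqrt{\delta_k}V_k$. This comparison gives
\[
\limsup_k\F_k(B_{\rho_k})/\delta_k\le\int_{B_\rho}W(e(V)).
\]
Also $\int_OW(e(v))\le\liminf_k\W_k(O)/\delta_k$ for every open $O\Subset B_\rho$. Hence $v$ minimizes the elastic energy in $B_\rho$. Taking $V=v$ and $O\uparrow B_\rho\setminus\ov{B_\theta}$, we get
\[
\limsup_k\F_k(B_\theta)/\delta_k\le\int_{B_\theta}W(e(v))\le C_0\theta^2,
\]
where $C_0$ does not depend on $\theta$. This is a contradiction if $C_0\theta<\frac12$.
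\end{proof}

From now on in this section, $(S,u)$ is $\delta_0$-flat in $B_1$ with $\Pi=\R^2_-$, and $g\le\delta_0$. Except in the proof of Lemma \ref{lem:decay}, $o(1)$ denotes a quantity that vanishes with $\delta_0$.

For all $\rho\in(0,1)$ outside a set of measure $o(1)$, the slice $S\cap\partial B_\rho$ is close in measure to a half-circle, so it has at least two boundary points. By the coarea formula, $\int_0^1\#(\partial^*S\cap\partial B_\rho)\,d\rho\le2+\delta_0$. Hence, for some $\rho=1-o(1)$, the slice is a single arc with endpoints $\pm e_1+o(1)$. By (F) these points are joined by a simple arc $\Gamma$, contained in $\partial^*S$ up to a null set, which has $S$ on its right at almost every point. Its length is $2+o(1)$. So it has an arclength parametrization with $\gamma(t)=te_1+o(1)$ uniformly and $\gamma'=e_1+o(1)$ in $L^2$. The measure
\[
\nu(B):=\W(B)+\Su(B\setminus\Gamma)
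\]
satisfies $\nu(B_1)=o(1)$.

For an interval $I=[t_1,t_2]$ let $d(I):=t_2-t_1-|\gamma(t_2)-\gamma(t_1)|$. This quantity increases with $I$, and $\int_I|\gamma'-e|^2=2d(I)$ when $e$ is the direction of the chord. For $|t|\le\frac34$, $r\le\frac18$ and $I=[t-r,t+r]$ we define the \emph{excess}
\[
X(t,r):=\frac1r\Big(\nu\big(B_r(\gamma(t))\big)+\Hs\big(B_r(\gamma(t))\cap\Gamma\setminus\gamma(I)\big)+d(I)\Big).
\]
If $t,t'$ belong to an interval $I'$ and $\gamma(t')\in B_\rho(\gamma(t))$, then
\begin{equation}\label{eq:return}
|t'-t|\le\rho+d(I').
\end{equation}
It follows that $X(t,\frac18)=o(1)$ and that $X(t,\theta r)\le3X(t,r)/\theta$ for $\theta\in(0,1)$.

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,\frac18)$ and $\delta_2,C_1>0$ such that, if $X(t,r)\le\delta_2$, then
\[
X(t,\theta r)\le\tfrac12X(t,r)+C_1(g+\Lambda\sqrt r).
\]
The term $g$ can be omitted in the \emph{coherent case} $\Hs(J_u\cap B_r(\gamma(t)))=0$, and in the \emph{incoherent case} $\Hs(\gamma(I)\setminus J_u)=0$.
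\end{lemma}

\begin{proof}
We argue by contradiction for a fixed $\theta$, and omit the index $k$ of the sequence where possible. We normalize $t=0$, $r=1$, $\gamma(0)=0$, with the chord of $\gamma(I)$ in the direction $e_1$. Then $\delta:=X(0,1)\to0$, $X(0,\theta)>\delta/2$ and $\Lambda=o(\delta)$. Outside the two special cases we also have $g=o(\delta)$. Since $\gamma'\to e_1$ in $L^2(I)$ and the rest of $\partial^*S\cap B_1$ has vanishing length, $S\to\R^2_-$ in $L^1(B_1)$.

\step{Step 1 (Two good points).}
The measure
\[
\mathfrak m:=\nu\res B_1+\Hs\res(B_1\cap\Gamma\setminus\gamma(I))+\gamma_\#\big((1-\gamma_1')\,dt\res I\big)
\]
has mass $\delta$. Apply the weak maximal inequality to its projection on the $x_1$-axis. We find $\xi_\pm$, with $\pm\xi_\pm\in(\frac12,\frac34)$, such that
\begin{equation}\label{eq:maximal}
\mathfrak m(\{|x_1-\xi_\pm|\le\rho\})\le C\delta\rho\qquad\text{for all }\rho>0 .
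\end{equation}
Choose $P_\pm=\gamma(t_\pm)$ in $\gamma(I)$ with first coordinate $\xi_\pm$. Since $|\gamma'-e_1|^2=2(1-\gamma_1')$, estimate \eqref{eq:maximal} implies
\begin{equation}\label{eq:cone}
|\gamma(t)-P_\pm-(t-t_\pm)e_1|\le C\sqrt\delta\,|t-t_\pm|\qquad\text{for }t\in I .
\end{equation}
For $P\in\{P_-,P_+\}$ consider the two cones
\[
\mathcal C^\pm_P:=\{x\in B_{9/10}:\pm(x-P)\cdot e_2>\tfrac1{10}|(x-P)\cdot e_1|\}.
\]
If $x\in\mathcal C^\pm_P$, then the ball $B_{c|x-P|}(x)$ misses $\gamma(I)$, and by \eqref{eq:maximal} its energy is at most $C\delta|x-P|$. By Lemma \ref{lem:elimination}, the set $\Sigma$ is null in the four cones. For the same reason it is eventually null in every compact subset of $B_1\setminus\R$. The upper cones lie in the film and the lower cones lie in $S$.

\step{Step 2 (A good quadrilateral).}
By Korn's inequality there are infinitesimal rigid motions $a^\pm$ such that $v_k:=(u-a^\pm)/\sqrt\delta$ converges weakly in $H^1_\loc(B_1^\pm)$ to some $v$, along a subsequence. We define $v_k$ by the same formula in $\mathcal C_P^\pm$. Since $\|e(v)\|_{L^2}\le C$, we have $v\in H^1(B_1\setminus\R)$.

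On the part of a cone where $2^{-j-1}<|x-P|<2^{-j+1}$, Korn's inequality and \eqref{eq:maximal} give $\int|\nabla v_k-R_j|^2\le C2^{-j}$ with $R_j$ skew. Consecutive parts overlap, so $|R_{j+1}-R_j|\le C2^{j/2}$ and $|R_j|\le C2^{j/2}$. Thus $\int|\nabla v_k|^2\le C2^{-j}$ on the $j$-th part, and
\[
\int_{\mathcal C^\pm_P}\frac{|\nabla v_k|^{3/2}}{|x-P|}\,dx\le C .
\]
Using polar coordinates about $P_\pm$, we can choose $h\in(\frac12,\frac34)$ such that $v_k$ is bounded in $W^{1,3/2}$ on each side of the open quadrilateral $Q_k$ with vertices $P_-,he_2,P_+,-he_2$. This quadrilateral contains $B_{1/4}$, and by \eqref{eq:cone} we have $\gamma(I)\cap Q_k=\gamma((t_-,t_+))$. The chord $[P_-,P_+]$ cuts it into two triangles.

Along a subsequence $Q_k\to Q$. We identify $Q_k$ with $Q$ by the map that is affine on each triangle; this map tends to the identity in the Lipschitz norm. In one dimension $W^{1,3/2}$ embeds compactly in $H^{5/8}$. So the traces of $v_k$ on the upper and on the lower half of $\partial Q$ converge in $H^{5/8}$ to those of $v$, and the differences have extensions to the two triangles that tend to zero in $H^1$. Consequently every $V\in H^1(Q\setminus\R)$ with $V=v$ on $\partial Q$ is a strong $H^1$ limit of fields $V_k$ on the two triangles with $V_k=v_k$ on $\partial Q_k$.

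In the coherent case $u\in H^1(B_1)$, and we take $a^+=a^-$. Then $v\in H^1(Q)$. The traces on $\partial Q_k$ belong to $H^{1/2}(\partial Q_k)$, so they are continuous at $P_\pm$. In this case we use only $V\in H^1(Q)$, and we obtain $V_k\in H^1(Q_k)$.

\step{Step 3 (Comparison).}
Inside $Q_k$, replace $S$ by the lower triangle and $u$ by $a^\pm+\sqrt\delta\,V_k$. No surface is created on $\partial Q_k$. The chord costs at most $(1+g)|P_+-P_-|$. In general the extra cost $g|P_+-P_-|$ is $o(\delta)$. In the coherent case it is absent, and in the incoherent case the original arc carries the same factor $1+g$. So in all cases
\begin{equation}\label{eq:comparison}
\limsup_k\frac{\nu(Q_k)+\Hs(Q_k\cap\Gamma\setminus\gamma(I))+d([t_-,t_+])}\delta\le\int_QW_0(e(V)).
\end{equation}
As in Lemma \ref{lem:elimination}, lower semicontinuity shows that $v$ minimizes the right side. By (R) and Korn's inequality, $\int_{B_\theta}W_0(e(v))\le C_0\theta^2$, with $C_0$ independent of $\theta$.

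Now take $V=v$. Then all the non-elastic terms in the numerator of \eqref{eq:comparison} are $o(\delta)$, and $\limsup_k\W(B_\theta)/\delta\le C_0\theta^2$. Using \eqref{eq:return} with $I'=[t_-,t_+]$, we obtain $X(0,\theta)\le(C_0\theta+o(1))\delta$. This is a contradiction if $C_0\theta<\frac12$.
\end{proof}

\begin{proposition}\label{prop:curve}
If $\delta_0$ is small enough, the following assertions hold.
\begin{itemize}
\item[(a)] $\Sigma\cap B_{2/3}=\Gamma\cap B_{2/3}$ up to a null set, and $\gamma|_{[-7/10,7/10]}$ extends to a $2$-bi-Lipschitz embedding of $\R$.
\item[(b)] There is $r_0>0$, depending on $(S,u)$, such that
\[
d([t-r,t+r])+\int_{B_r(\gamma(t))\setminus\Gamma}|\nabla u|^2\le Cgr\qquad\text{for }|t|\le\tfrac35,\ r\le r_0 .
\]
\item[(c)] If $|t|\le\frac35$ and $\gamma(t)$ is not a front, then $\gamma$ is $C^{1,\beta}$ near $t$.
\end{itemize}
\end{proposition}

\begin{proof}
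Define $\beta$ by $\theta^{2\beta}=\frac12$. Iterating Lemma \ref{lem:decay} gives
\begin{equation}\label{eq:iterated}
X(t,r)\le o(1)\,r^{2\beta}+Cg\qquad\text{for }|t|\le\tfrac34,\ r\le\tfrac18 .
\end{equation}
Let $x\in B_{2/3}\setminus\Gamma$ and $\rho:=\min\{\operatorname{dist}(x,\Gamma),\frac1{20}\}$. Then $\F(B_\rho(x))=\nu(B_\rho(x))=o(1)\rho$. If $\rho=\frac1{20}$ this follows from $\nu(B_1)=o(1)$. Otherwise it follows from \eqref{eq:iterated}, with radius $2\rho$, at a nearest point of $\Gamma$. By Lemma \ref{lem:elimination}, the set $\Sigma$ is null near $x$, and $u$ is of class $H^1$ there.

By \eqref{eq:iterated}, the map $\gamma$ is $(1+o(1))$-bi-Lipschitz on $[-\frac34,\frac34]$. The maximal inequality gives $t_\pm$, with $\pm t_\pm\in(\frac7{10},\frac34)$, such that $|\gamma(t)-\gamma(t_\pm)-(t-t_\pm)e_1|\le o(1)|t-t_\pm|$ for all $t$. We continue $\gamma|_{[t_-,t_+]}$ by two horizontal rays. This proves (a).

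Let $\Psi$ be the extension given by (T). By (J) and \eqref{eq:iterated}, there is $r_1>0$ such that
\[
\int_{\Psi(B_r^\pm(t))}|\nabla u-R^\pm_{t,r}|^2\le Cgr\qquad\text{for }|t|\le\tfrac35,\ r\le r_1,
\]
with $R^\pm_{t,r}$ skew. In particular $\nabla u$ is square integrable up to $\Gamma$ from each side. Comparing dyadic radii gives $|R^\pm_{t,r}|\le C\sqrt{g/r}+C'$, where $C'$ depends on $(S,u)$ but not on $t$ or $r$. For small $r$ the first term dominates, and (b) follows.

Near a point that is not a front, one of the two special cases of Lemma \ref{lem:decay} holds at all small scales. There $X(t,r)\le C'r^{2\beta}$, and (c) follows from Campanato's criterion applied to $\gamma'$.
\end{proof}

\section{Delamination fronts}\label{sec:fronts}

For an interface parametrized by $\gamma$ we set $D:=\{t:\gamma(t)\in J_u\}$.

\begin{definition}
A \emph{blow-up sequence} consists of $\Lambda_k$-minimizers $(S_k,u_k)$ in $B_k$, with adhesion $g_k$, that have the following properties.
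\begin{itemize}
\item[(B1)] Up to null sets, both $\Sigma_k$ and $\partial^*S_k$ coincide in $B_k$ with the image $\Gamma_k$ of a $2$-bi-Lipschitz arclength parametrization $\gamma_k:\R\to\R^2$. The set $S_k$ lies on its right, $\gamma_k(0)=0$, and $\gamma_k'\to e_1$ in $L^2_\loc$.
\item[(B2)] For some $M_0$, $\int_{B_r(\gamma_k(t))\setminus\Gamma_k}|\nabla u_k|^2\le M_0g_kr$ whenever $|t|,r\le k/2$.
\item[(B3)] $\Lambda_k=o(g_k^2)$.
\end{itemize}
\end{definition}

Take minimizers as in Proposition \ref{prop:curve} with $g_k\to0$, and points $\gamma_k(t_k)$ with $|t_k|\le\frac47$. Rescale them about these points by any radii $r_k$ below a threshold that depends on the $k$-th minimizer. By (a) and (b) of that proposition, suitable rotations of the rescalings form a blow-up sequence.

\begin{lemma}\label{lem:blowup}
Along a subsequence of any blow-up sequence, $D_k$ converges in $L^1_\loc$ to a set $K$ that is empty, or $\R$, or a half-line. If $K\ne\R$, there is a flat minimizer $v$ with $\{[v]\neq0\}=K$ such that
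\[
g_k^{-1/2}\nabla u_k\rightharpoonup\nabla v\quad\text{and}\quad g_k^{-1/2}e(u_k)\to e(v)\qquad\text{in }L^2_\loc(\R^2).
\]
\end{lemma}

\begin{proof}
Let $\Psi_k$ extend $\gamma_k$ as in (T). Restrict $u_k/\sqrt{g_k}$ to the film and to the substrate, and extend the two restrictions across $\Gamma_k$ by reflection in the coordinates $\Psi_k$. Call the extensions $v_k^+$ and $v_k^-$. They satisfy $\int_{B_r(\gamma_k(t))}|\nabla v_k^\pm|^2\le Cr$ for $|t|,r\le ck$. So the trace of $v_k^\pm$ at $\gamma_k(t)$ is within $C\sqrt r$ of its mean on $B_r(\gamma_k(t))$. The functions $w_k:=(v_k^+-v_k^-)\circ\gamma_k$ are thus uniformly $\frac12$-H\"older continuous, and $D_k=\{w_k\neq0\}$ up to a null set. If $w_k(0)$ is unbounded, the lemma holds with $K=\R$.

Otherwise we subtract a common constant and pass to a subsequence, so that $v_k^\pm\rightharpoonup\hat v^\pm$ in $H^1_\loc(\R^2)$. Let $v:=\hat v^\pm$ on $\R^2_\pm$. Then \eqref{eq:growth} holds, and $w_k\to[v]$ locally uniformly. Set
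\[
\mathcal G_k(B):=\frac{\F_k(B)-\Hs(\Gamma_k\cap B)}{g_k}=\frac{\W_k(B)}{g_k}+|D_k\cap\gamma_k^{-1}(B)| .
\]
On open balls, the lower limit of each of the two terms is at least the corresponding term of $\mathcal G(v;B)$.

Let $V-v\in H^1(\R^2\setminus\R)$ be supported in $B_\rho$. Extend the two halves of $V-v$ by even reflection, and add them to $\hat v^\pm$. This gives $\hat V^\pm\in H^1_\loc(\R^2)$. We claim that $(\hat V^+-\hat V^-)\circ\gamma_k\to[V]$ in $H^{1/2}_\loc$. For smooth functions this follows from (B1). The general case follows by density, because the trace operators on $\Gamma_k$ are uniformly bounded. We extend the error in the coordinates $\Psi_k$ and subtract it from $\hat V^+$. In this way we obtain $V_k^\pm\to\hat V^\pm$ in $H^1(B_{\rho+1})$ such that $(V_k^+-V_k^-)(\gamma_k(t))=[V](t)$ whenever $\gamma_k(t)\in B_{\rho+1}$.

Increase $\rho$ so that a weak$^*$ limit of the measures $(|\nabla v_k^+|^2+|\nabla v_k^-|^2)\,dx$ does not charge $\partial B_\rho$. Let $\chi$ be a cutoff between $B_\rho$ and $B_{\rho+h}$. As a competitor we keep $S_k$ and use $\sqrt{g_k}\,(\chi V_k^\pm+(1-\chi)v_k^\pm)$ on the two sides. Letting $k\to\infty$ and then $h\to0$, we get
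\[
\limsup_k\mathcal G_k(B_\rho)\le\mathcal G(V;B_\rho).
\]
Hence $v$ is a flat minimizer. With $V=v$ we see that both terms of $\mathcal G_k(B_\rho)$ converge. This gives the strong convergence of the strains, and $D_k\to\{[v]\ne0\}$ in $L^1_\loc$. Theorem \ref{thm:flat} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We may assume that $B_R(x)=B_1$ and $\Pi=\R^2_-$. As the arc of the statement we take $\gamma([-\frac59,\frac59])$. By Proposition \ref{prop:curve} and connectedness, only (ii) remains to be proved.

Fix $\eta:=1/100$. If $g_0$ is small, there is $r_2>0$, depending on $(S,u)$, with the following property. For $|t|\le\frac47$ and $r\le r_2$ there is a set $K_{t,r}$, which is empty, or $\R$, or a half-line, such that
\begin{equation}\label{eq:close}
|(D\triangle K_{t,r})\cap(t-r,t+r)|\le\eta r .
\end{equation}
Otherwise we could choose a blow-up sequence that contradicts Lemma \ref{lem:blowup}.

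Call $(t,r)$ \emph{balanced} if $|D\cap(t-r,t+r)|=r$. For such a pair, $K_{t,r}$ is a half-line whose endpoint is within $\eta r$ of $t$. By \eqref{eq:close}, the sets $K_{t,\rho}$ and $K_{t,2\rho}$ differ by at most $3\eta\rho$ in $(t-\rho,t+\rho)$. By induction, whenever $\rho=2^jr\le r_2$, the set $K_{t,\rho}$ is a half-line with the same orientation as $K_{t,r}$, and its endpoint is within $3\eta\rho$ of $t$. So there is a half-line $K$ with endpoint $t$ such that
\begin{equation}\label{eq:allscales}
|(D\triangle K)\cap(t-\rho,t+\rho)|\le8\eta\rho\qquad\text{for }r\le\rho\le r_2/2 .
\end{equation}

Let $\gamma(t_0)$ be a front with $|t_0|\le\frac59$. Arbitrarily close to $t_0$ there are density points of $D$ and of its complement. By continuity of averages, there are balanced pairs converging to $(t_0,0)$. Hence \eqref{eq:allscales} holds at $t=t_0$ for all $\rho\le r_2/2$.

Suppose that $\gamma(t_0+h)$ is another such front, with $0<h\le r_2/4$. The estimate at $t_0$ shows that $|D\cap(t_0,t_0+2h)|$ is within $16\eta h$ of $0$ or of $2h$. The estimate at $t_0+h$ shows that it is within $8\eta h$ of $h$. These statements are incompatible. So the fronts are uniformly separated, which proves (ii).
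\end{proof}

We now balance the driving force \eqref{eq:force} against surface tension.

\begin{lemma}\label{lem:balance}
Suppose that $K=(0,\infty)$ in Lemma \ref{lem:blowup}, and let $\psi\in C_c^\infty(\R^2\setminus\{0\})$. Then the vectors
\[
A_k(\psi):=\int(1+g_k\mathbf 1_{D_k})\,\gamma_k'\,(\psi\circ\gamma_k)'\,dt
\]
satisfy $|A_k(\psi)|=O(g_k)$ and $A_k(\psi)\cdot e_2=g_k\big(\int_\R\psi f\,dx+o(1)\big)$.
\end{lemma}

\begin{proof}
For a unit vector $\mathbf n$, transport $(S_k,u_k)$ by the map $x\mapsto x+\tau\psi(x)\mathbf n$. Since $u_k$ is of class $H^1$ on each side of $\Gamma_k$, this gives a competitor. The energy changes by
\[
\tau\Big(A_k(\psi)\cdot\mathbf n+\int\big(W_k\mathbf n-\sigma(u_k)\partial_{\mathbf n}u_k\big)\cdot\nabla\psi\,dx\Big)+O(\tau^2),
\]
uniformly in $k$, where $W_k$ is the elastic energy density. By almost minimality, the coefficient of $\tau$ is $O(\sqrt{\Lambda_k})=o(g_k)$. The bulk integral is $O(g_k)$ by (B2).

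By Lemma \ref{lem:blowup} the normalized stresses converge strongly and the normalized gradients converge weakly. So the bulk integral divided by $g_k$ tends to the same expression for $v$. The field $W_0(e(v))e_2-\sigma(v)\partial_2v$ is divergence free in each half-plane. Hence, for $\mathbf n=e_2$, the limit is $-\int_\R\psi f\,dx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spiral}]
Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Define the averaged tangents of the two branches at scale $r$ by
\[
T^\pm(r):=\mp\int_{\{\pm t>0\}}(1+g\mathbf 1_D)\,\gamma'(t)\,\frac d{dt}\zeta\Big(\frac{|\gamma(t)-x_0|}r\Big)\,dt .
\]
Let $M:=2$ in case (i) and $M:=e^{\pi/|\varepsilon|}$ in case (ii). Denote by $\Theta^\pm(r)$ the oriented angle from $T^\pm(r)$ to $T^\pm(r/M)$.

Consider any sequence of fronts of minimizers with $g_k\to0$, and radii $r_k$ so small that the rescalings form a blow-up sequence with $K=(0,\infty)$. Such radii exist because fronts are isolated. In the rescaled coordinates (B1) gives
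\begin{equation}\label{eq:directions}
T_k^\pm(1)\to e_1,\qquad T_k^\pm(1/M)\to e_1,\qquad\gamma_k(t)/t\to e_1\ \text{ uniformly for }1/M\le|t|\le1 .
\end{equation}
Let $\psi(x):=\zeta(|x|)-\zeta(M|x|)\ge0$. Let $\psi^\pm$ be its product with an angular cutoff that equals $1$ near the half-axis through $\pm e_1$ and $0$ near the opposite one. For large $k$,
\[
T^\pm_k(1/M)-T^\pm_k(1)=\pm A_k(\psi^\pm).
\]
By \eqref{eq:directions} and Lemma \ref{lem:balance}, along a subsequence,
\begin{equation}\label{eq:angle}
\frac{\Theta^\pm(r_k)}{g_k}\longrightarrow\int_{\{\pm x>0\}}\psi(x)\,xf(x)\,\frac{dx}{|x|}.
\end{equation}

We apply Lemma \ref{lem:force}. In case (i), the limit for the sign $-$ is positive and finite. In case (ii), the limit for the sign $+$ equals $\frac\alpha\pi\log M$, because $\sum_{j\in\mathbb Z}\psi(M^jx)=1$. Since the sequence was arbitrary, an argument by contradiction gives the following. If $g$ is small enough, there is $r_3>0$, depending on the minimizer, such that for all $r\le r_3$
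\[
cg\le\Theta^-(r)\le Cg\quad\text{in case (i)},\qquad\Big|\Theta^+(r)-\frac{\alpha g}\pi\log M\Big|\le\eta g\log M\quad\text{in case (ii)}.
\]
By \eqref{eq:directions} we may also assume that $T^\pm(r)$, $T^\pm(r/M)$ and the vectors $(\gamma(t)-x_0)/t$ with $r/M\le|t|\le r$ all lie in a sector of opening $\pi/4$. Consequently, for $M^{-n-1}r_3\le|t|\le M^{-n}r_3$ and either sign,
\[
\vartheta(t)=\sum_{j=0}^{n-1}\Theta^\pm(M^{-j}r_3)+O(1),\qquad\log\frac1{|t|}=n\log M+O(1),
\]
with errors independent of $n$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C1}]
Setting $u=0$ in a ball shows that $\W(B_r(x))\le Cr$. The argument for Proposition \ref{prop:curve}(b) then gives $\int_{B_r(x)\setminus\partial S}|\nabla u|^2\le Cr$ for small $r$ and $x\in\partial S$ near $x_0$.

Suppose that $x_0=\gamma(0)$ is a front, and choose balanced pairs $(t_k,r_k)\to(0,0)$. Since $\gamma$ is $C^1$, a subsequence of the rotated rescalings is a blow-up sequence with $g_k=g$. The limit set $K$ is a half-line with endpoint $0$. After a reflection, $K=(0,\infty)$. As $\gamma_k'\cdot e_2\to0$, Lemma \ref{lem:balance} gives $\int\psi f=0$ for every $\psi$. Hence $f\equiv0$, which contradicts Lemma \ref{lem:force}.
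\end{proof}

\section{Existence}\label{sec:existence}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Set
\[
u_0(x):=\tau\chi(x_1)\mathbf 1_{\R^2_+}(x)\,e_2,
\]
where $\tau>0$ is so small that $\int_{B_1}W_0(e(u_0))\le\frac12$. For the chosen tensions,
\[
\Su(B)=\Hs\big(B\cap(\partial^*S\cup J_u)\big)+g\,\Hs(B\cap J_u).
\]

\step{Step 1 (A minimizer exists).}
Let $(S_k,u_k)$ be a minimizing sequence. We may assume that $S_k\to S_\infty$ in $L^1$ and that $u_k\to u$ as in (C), with $A\subset\ov{B_1}$. The pair $(S,u)$ with $S:=S_\infty\setminus A$ is admissible. Its elastic energy vanishes on $A$, and the elastic energy outside $A$ is lower semicontinuous by convexity. The term $\Hs(J_u)$ is lower semicontinuous by (C).

For all but countably many $y\in\R^2$, the jump set of $u+y\mathbf 1_S$ equals $\partial^*S\cup J_u$ up to a null set. Fix such a $y$ and apply (C) to $u_k+y\mathbf 1_{S_k}$. The set $A$ is unchanged, and the limit is $u+y\mathbf 1_S$. Hence $\Hs(\partial^*S\cup J_u)$ is also lower semicontinuous, and $(S,u)$ is a minimizer.

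\step{Step 2 (Minimizers are almost flat).}
Any minimizer is a $0$-minimizer in $B_1$. Comparison with $(\R^2_-,\sqrt g\,u_0)$ gives $\F(\ov{B_1})\le2+g$. By (F), the set $\partial^*S\cap\ov{B_1}$ contains, up to a null set, an arc $\Gamma$ from $-e_1$ to $e_1$. Therefore
\begin{equation}\label{eq:budget}
\W(B_1)+g\,\Hs(J_u\cap\ov{B_1})+\Hs(\Sigma\cap\ov{B_1}\setminus\Gamma)+\big(\Hs(\Gamma)-2\big)\le g .
\end{equation}
As $g\to0$, the arc $\Gamma$ converges to the diameter, $S\to\R^2_-$ in $L^1$, and the measures $\F$ converge weakly$^*$ in $B_1$ to $\Hs\res\R$. So the minimizers are $\delta_0$-flat in any fixed ball $B_R(x)\Subset B_1$ with $x\in\R$, once $g$ is small. For every $\rho<1$, Theorem \ref{thm:structure} thus applies around all points of $\Gamma\cap B_\rho$ for small $g$.

\step{Step 3 (There is a front).}
We claim that, for some $\rho<1$ and all small $g$, every minimizer has a front on $\Gamma\cap B_\rho$. Otherwise there are minimizers with $g_k\to0$, as fast as we wish, and with no front on $\Gamma_k\cap B_{1-1/k}$. The set $\Gamma_k\cap B_{1-2/k}$ lies in a subarc of $\Gamma_k$ contained in $B_{1-1/k}$. By connectedness this subarc is entirely coherent or entirely incoherent. The second alternative is excluded, since $\Hs(J_{u_k}\cap\ov{B_1})\le1$ by \eqref{eq:budget}.

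For small $h>0$ consider the connected Lipschitz domain
\[
O_h:=B_{1-h}\cup\big(B_2\cap\{|x_2|>h\}\big).
\]
By the previous paragraph and \eqref{eq:budget}, $\Hs(J_{u_k}\cap O_h)\to0$, while the strains of $u_k/\sqrt{g_k}$ are bounded in $L^2(B_2)$. By (K) and the boundary condition, $u_k/\sqrt{g_k}$ agrees, outside a set of vanishing measure, with a bounded sequence in $H^1(O_h)$. A diagonal argument gives a limit $v$ that belongs to $H^1(O_h)$ for every small $h$, equals $u_0$ outside $B_1$, and satisfies $e(v)\in L^2(B_2\setminus\R)$. By Korn's inequality $v\in H^1(B_2^\pm)$, so $[v]\in H^{1/2}(-2,2)$. But $[v]=0$ on $(-1,1)$ and $[v]=\tau e_2$ on $(1,2)$, and a function in $H^{1/2}$ has no jumps. This contradiction proves the claim.

The last assertion of the theorem follows from Theorem \ref{thm:spiral}.
\end{proof}

\end{document}
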